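\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\,\mathrm d}
\newcommand{\hc}{\mathbf c}
\newcommand{\Gal}{\mathscr G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\vol}{vol}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[Covers of finite-area surfaces]{Covers of finite-area hyperbolic surfaces: infinite volume mixing asymptotics and amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the horocycle and geodesic flows on regular covers of finite-area hyperbolic surfaces, with or without cusps. On $\Z^d$-covers we prove a complete asymptotic expansion of the correlations. It contains logarithmic terms precisely when the cover unwinds a cusp. For an arbitrary deck group, we prove that the flows are Krickeberg mixing if and only if the group is amenable.
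\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma_0$ be a torsion-free discrete subgroup of $G=\mathrm{PSL}_2(\R)$, and let $S_0=\Gamma_0\backslash\mathbb H$. The geodesic flow $g_t$ and the horocycle flow $h_t$ act on the unit tangent bundle $M_0=\Gamma_0\backslash G$ and preserve its volume. When this volume is infinite, correlations tend to zero, and one asks for their rate of decay. A flow $\phi_t$ is \emph{Krickeberg mixing}, or \emph{locally mixing}, if there is a positive function $R$ such that
\[
 \lim_{t\to\infty}\frac{\langle v\circ\phi_t,w\rangle}{R(t)}=\vol(v)\vol(\overline w)
 \qquad\text{for all } v,w\in\mathscr C_c^\infty(M_0).
\]

For $\Z^d$-covers of compact surfaces, Oh and Pan \cite{OP} proved this for the geodesic flow. Dolgopyat, N\'andori and P\`ene \cite{DNP} then obtained a complete expansion in powers of $1/t$. Flaminio and Ravotti \cite{FR} used representation theory to give a complete expansion for the horocycle flow in powers of $1/\log t$, and they proposed the case of a base with cusps as a further problem. Ceki\'c, Lefeuvre and Mu\~noz-Thon \cite{CLM} have since treated isometric extensions of Anosov flows, again over a closed base.

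For a base with cusps, the leading term is due to Pan \cite{Pan}, who built on Ledrappier and Sarig \cite{LS}. Epstein \cite{Eps} had earlier solved the related problem of counting closed geodesics. The difficulty is that winding around a cusp has Cauchy tails, so that the leading eigenvalue is not a differentiable function of the character. Kim, Oh and Pan \cite{KOP} recently proved complete expansions for cusped groups in higher rank, but there the cocycle has exponential moments and the limit law is Gaussian. Our first result, Theorem~\ref{A}, gives the complete expansion over every finite-area base. Its form differs from the one in the compact case.

Our second result, Theorem~\ref{B}, removes the commutativity of the deck group. Ratio limit theorems for random walks on amenable groups go back to Avez \cite{Ave}; see \cite{DS,GT} for non-symmetric walks and for extensions of Gibbs--Markov maps. Boulanger \cite{Bou} related orbit counting for Kleinian groups to the heat kernel, and Katsuda \cite{Kat} studied heat kernels and closed geodesics on nilpotent covers of compact surfaces. We know of no earlier proof of Krickeberg mixing for these flows on general nilpotent or amenable covers.

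\subsection{The flows}

Put $K=\mathrm{PSO}(2)$ and
\[
 a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
 n_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
\]
Then $g_t(x)=xa_t$ and $h_t(x)=xn_t$. We write $\pi(g)v(x)=v(xg)$, and $r(g)=r$ if $g\in Ka_rK$ with $r\ge0$. The volume on $M_0$ is normalised so that it projects to the hyperbolic area. The Laplacian $\Delta$ is non-negative, and $\lambda_0$ is the bottom of its spectrum on $S_0$. For $\lambda\in[0,\frac14]$ we define $\kappa=\kappa(\lambda)\in[0,\frac12]$ by
\[
 \lambda=\kappa(1-\kappa).
\]

\subsection{Covers of finite-area surfaces}

Let $\Gamma$ be a torsion-free lattice, and let $|S|$ be the area of $S=\Gamma\backslash\mathbb H$. The surface $S$ is the union of a compact core $S^c$ and of $\nu\ge0$ cusps $C_j\simeq\{x+iy:y\ge1\}/\Z$, each of area $1$. A regular cover $S_0$ corresponds to a normal subgroup $\Gamma_0$ of $\Gamma$, and its deck group is $\Gal=\Gamma/\Gamma_0$.

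If $\Gal$ is infinite Abelian, we replace $S$ by a finite cover so that $\Gamma_0$ is the kernel of a surjection $\psi\colon\Gamma\to\Z^d$. Let $\gamma_j$ be the loop around $C_j$, let $p$ be the dimension of the span of the vectors $\psi(\gamma_j)$, and put
\[
 q=d-p,\qquad D=p+q/2 .
\]
We choose the basis of $\Z^d$ so that this span is $\R^p\times\{0\}$. For $\theta=(\theta',\theta'')\in\R^p\times\R^q$, set $\alpha_j(\theta)=\theta\cdot\psi(\gamma_j)$ and
\[
 \|\theta'\|_*=\frac{2\pi}{|S|}\sum_j|\alpha_j(\theta)|,\qquad
 Q(\theta'')=\frac{4\pi^2}{|S|}\|\omega\|_{L^2(S)}^2 .
\]
Here $\omega$ is the $L^2$ harmonic one-form with periods $(0,\theta'')\cdot\psi$. The first expression is a norm on $\R^p$, and the second is a positive definite quadratic form on $\R^q$. Finally, let
\[
 \sigma=\frac1{|S|}\int_{\R^d}e^{-\|\theta'\|_*-Q(\theta'')}\D\theta .
\]

\subsection{Mixing asymptotics on Abelian covers}

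\begin{bigthm}\label{A}
Let $S_0$ be a $\Z^d$-cover of a finite-area hyperbolic surface, and let $v,w\in\mathscr C_c^\infty(M_0)$. There are constants $c_{j,l}$, for $0\le l\le j$, such that for every $N\ge0$, as $T=2\log t\to\infty$,
\[
 \langle v\circ h_t,w\rangle=\frac1{T^{D}}\Bigg(\sum_{j=0}^N\sum_{l=0}^jc_{j,l}\frac{(\log T)^l}{T^j}
 +O\bigg(\frac{(\log T)^{N+1}}{T^{N+1}}\bigg)\Bigg).
\]
We have
\[
 c_{0,0}=\sigma\vol(v)\vol(\overline w),\qquad c_{1,1}=-2pD\,c_{0,0}.
\]
If $p=0$, then $c_{j,l}=0$ for all $l\geq1$. The same statements hold for $\langle v\circ g_T,w\rangle$.
\end{bigthm}

For compact $S$ this is the main theorem of \cite{FR}, up to the normalisation of the volume. The leading term is the one found in \cite{Pan}. The formula for $c_{1,1}$ shows that an expansion in pure powers is false whenever $p\ge1$, and that the relative error in Pan's theorem has exact order $(\log T)/T$ for observables of non-zero integral.

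\subsection{Amenable covers}

Fix $o\in S_0$. Write the heat kernel as $p_t(o,o)=\int e^{-t\lambda}\D\mu_o(\lambda)$, where $\mu_o$ is the spectral measure of $\Delta$ at $o$, and define
\[
 \rho(r)=\int_{[0,1/4]}e^{-\kappa(\lambda)r}\D\mu_o(\lambda).
\]

\begin{bigthm}\label{B}
For a regular cover of a finite-area hyperbolic surface, the following are equivalent:
\begin{enumerate}
\item the deck group is amenable;
\item the horocycle flow is Krickeberg mixing;
\item the geodesic flow is Krickeberg mixing.
\end{enumerate}
When they hold, all continuous compactly supported $v,w$ satisfy
\begin{equation}\label{mix}
 \lim_{g\to\infty}\frac{\langle\pi(g)v,w\rangle}{\rho(r(g))}=\vol(v)\vol(\overline w).
\end{equation}
The rate is thus $\rho(t)$ for $g_t$ and $\rho(2\log t)$ for $h_t$. If $\log p_r(o,o)=o(\sqrt r)$, then $\rho(r)\sim p_r(o,o)$.
\end{bigthm}

For example, let $S$ be compact, so that $p_r(o,o)$ decays like the return probability of a random walk on $\Gal$ \cite{PSC}. If $\Gal$ is nilpotent of growth degree $k$, the horocycle flow mixes at a rate comparable to $(\log t)^{-k/2}$. If $\Gal$ is polycyclic of exponential growth, the logarithm of the rate is comparable to $-(\log t)^{1/3}$.

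The method also applies to surfaces without symmetries.

\begin{bigthm}\label{C}
Let $S_0$ be a complete hyperbolic surface with $\lambda_0=0$ on which every positive harmonic function is constant. Then \eqref{mix} holds. In particular, whenever the geodesic flow is ergodic for the volume, both flows are Krickeberg mixing.
\end{bigthm}

For non-Abelian covers we obtain only the leading term. We also do not address local mixing towards measures other than the volume on non-amenable covers.

\subsection{Outline of the paper}

In Section~\ref{S2} we express correlations on an arbitrary surface through the spectral measures of $\Delta$ near zero. In Section~\ref{S3} we show that the lowest twisted eigenvalue solves a holomorphic equation in the character $\theta$ and in the extra variables $|\alpha_j(\theta)|^{1-2\kappa}$. The dependence of the exponent on $\kappa$ produces the logarithms, which we extract in Section~\ref{S4}. Theorems~\ref{B} and~\ref{C} are proved in Section~\ref{S5}, which uses only Section~\ref{S2}.

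\section{Asymptotics of correlations}\label{S2}

In this section $\Gamma_0$ is any torsion-free discrete subgroup. We write $\varGamma$ for Euler's function and $(a)_n=a(a+1)\cdots(a+n-1)$.

\subsection{The complementary series}

We recall the standard model \cite{Kna}; see \cite{EO} for related asymptotics of its matrix coefficients. In a suitable angle coordinate on the boundary circle, $a_r$ acts by $\tan(a_r(\vartheta)/2)=e^{-r}\tan(\vartheta/2)$. Its derivative is
\[
 J_r(\vartheta)=\frac{e^{-r}}{\cos^2(\vartheta/2)+e^{-2r}\sin^2(\vartheta/2)}.
\]
The non-trivial non-tempered irreducible unitary representations of $G$ are
\[
 \pi_\kappa(g)F=|(g^{-1})'|^{1-\kappa}\,F\circ g^{-1},\qquad 0<\kappa<\tfrac12 .
\]
The vectors $e_n=e^{in\vartheta}$ form an orthogonal basis of eigenvectors for $K$, with
\[
 \|e_n\|^2=b_n:=(\kappa)_{|n|}/(1-\kappa)_{|n|}.
\]
The Laplace eigenvalue of $e_0$ is $\kappa(1-\kappa)$. Put
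\[
 I_{n,m}(\kappa,r)=\int_{-\pi}^\pi J_r(\vartheta)^\kappa e^{in\vartheta-im\,a_r(\vartheta)}\frac{\D\vartheta}{2\pi}.
\]
This function is entire in $\kappa$ and real for real $\kappa$. We have
\begin{equation}\label{coef}
 \langle\pi_\kappa(a_r)e_n,e_m\rangle=b_mI_{n,m}(\kappa,r)=(-1)^{n+m}b_nI_{m,n}(\kappa,r).
\end{equation}
The first equality is a change of variables. The second follows from unitarity, since the rotation by $\pi$ conjugates $a_r$ to $a_{-r}$.

\begin{lemma}\label{Inm}
Let $\hc(\kappa)=\varGamma(\frac12-\kappa)/(\sqrt\pi\,\varGamma(1-\kappa))$ and $\kappa_+=\max(\Re\kappa,0)$. Uniformly for complex $|\kappa|\le\frac14$, for $r\ge0$ and for $n,m\in\Z$,
\[
 e^{\kappa r}I_{n,m}(\kappa,r)=(-1)^nb_n\hc(\kappa)+O\big((1+|m|)e^{(\kappa_+-1/2)r}\big).
\]
\end{lemma}

\begin{proof}
The main term is the beta integral $\int_{-\pi}^\pi|\cos(\vartheta/2)|^{-2\kappa}e^{in\vartheta}\D\vartheta/2\pi$. Both its integrand and that of $e^{\kappa r}I_{n,m}$ are bounded by $|\cos(\vartheta/2)|^{-2\kappa_+}$. Hence the set where $|\cos(\vartheta/2)|<e^{-r/2}$ contributes $O(e^{(\kappa_+-1/2)r})$. Outside this set we have $|a_r(\vartheta)|\le2e^{-r/2}$ and $e^rJ_r(\vartheta)=\cos^{-2}(\vartheta/2)(1+O(e^{-r}))$, which gives the claim.
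\end{proof}

Note that $\hc(0)=1$, that $\hc\ge1$ on $[0,\frac14]$, and that $\hc$ has no zero in $|\kappa|\le\frac14$. Fix a large constant $r_0$ and set
\[
 r_n=r_0+4\log(1+|n|),\qquad \Phi_n(\kappa)=I_{0,n}(\kappa,r_n).
\]
By Lemma~\ref{Inm}, the function $1/\Phi_n$ is holomorphic and $O(1+|n|)$ on $|\kappa|\le\frac14$. Also $\Phi_0(0)=1$.

\subsection{Reduction to the Laplacian}

We identify $L^2(S_0)$ with the space of $K$-invariant vectors. Let $P$ be the orthogonal projection onto it, and let $\mu_{f,f'}$ denote the spectral measures of $\Delta$. Decompose $v\in\mathscr C_c^\infty(M_0)$ as $\sum_nv_n$, where $v_n$ transforms under $K$ as $e_n$ does, and define
\[
 P_nv=P\pi(a_{r_n})v_n\in\mathscr C_c^\infty(S_0).
\]
The norms $\|P_nv\|\le\|v_n\|$ decay faster than any power of $|n|$. The support of $P_nv$ lies in the ball $B(o,r_n+O(1))$. Its integral is $\vol(v)$ if $n=0$, and zero otherwise.

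\begin{proposition}\label{red}
Let $0<\varepsilon\le\frac3{16}$ and $v,w\in\mathscr C_c^\infty(M_0)$. For $r\ge0$,
\[
 \langle\pi(a_r)v,w\rangle=\sum_{n,m}(-1)^m\int_{[0,\varepsilon]}\frac{\hc(\kappa)e^{-\kappa r}}{\Phi_n(\kappa)\Phi_m(\kappa)}\D\mu_{P_nv,P_mw}(\lambda)+O(e^{-\varepsilon r}).
\]
For $f,f'\in L^2(S_0)$,
\begin{equation}\label{sph}
 \langle\pi(a_r)f,f'\rangle=\int_{[0,\varepsilon]}\hc(\kappa)e^{-\kappa r}\D\mu_{f,f'}+O\big(e^{-\varepsilon r}\|f\|\|f'\|\big).
\end{equation}
\end{proposition}

\begin{proof}
We prove the identity for the pair $v_n,w_m$ in each irreducible representation, with an error $O((1+|n|+|m|)e^{-\varepsilon r}\|v_n\|\|w_m\|)$. It then suffices to integrate over the decomposition of $L^2(M_0)$ and to sum over $n$ and $m$. Put $\kappa_0=\kappa(\varepsilon)\in[\varepsilon,\frac14]$. In the trivial representation the identity is exact.

Consider $\pi_\kappa$ with $\kappa\le\kappa_0$. Apply Lemma~\ref{Inm} to whichever expression in \eqref{coef} has the smaller of the factors $b_n,b_m$. This gives
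\begin{multline*}
 \langle\pi_\kappa(a_r)e_n,e_m\rangle=(-1)^nb_nb_m\hc(\kappa)e^{-\kappa r}\\
 +O\big((1+|n|+|m|)e^{-r/2}\|e_n\|\|e_m\|\big).
\end{multline*}
By \eqref{coef} again, $P\pi_\kappa(a_{r_n})e_n=(-1)^nb_n\Phi_n(\kappa)e_0$. The main term is therefore the one in the statement.

In all other representations, the matrix coefficients of unit eigenvectors of $K$ are bounded by $I_{0,0}(\kappa,r)$ for some $\kappa\in[\kappa_0,\frac12]$. For the complementary series this follows from \eqref{coef}. For tempered representations it is the bound by the Harish-Chandra function $I_{0,0}(\frac12,r)$, see \cite{CHH}. The function $I_{0,0}(\cdot,r)$ is convex and symmetric about $\frac12$, so the bound is at most $I_{0,0}(\kappa_0,r)=O(e^{-\varepsilon r})$.

The case $n=m=0$ of these estimates gives \eqref{sph}.
\end{proof}

\section{Harmonic analysis on Abelian covers with cusps}\label{S3}

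In this section and the next, $S_0$ is a $\Z^d$-cover of $S$.

\subsection{Twisted Laplacians}

Choose closed real one-forms $\omega_\theta$ on $S$, linear in $\theta$, with periods $\theta\cdot\psi$ and equal to $\alpha_j(\theta)\D x$ on $C_j$. Their lifts to $S_0$ are $\mathrm d(\theta\cdot\Psi)$ for a map $\Psi\colon S_0\to\R^d$. Let $\mathrm d_\theta=\mathrm d+2\pi i\omega_\theta$ and $\Delta_\theta=\mathrm d_\theta^*\mathrm d_\theta$. Summing $fe^{-2\pi i\theta\cdot\Psi}$ over the fibres of the cover gives the Floquet decomposition
\[
 (L^2(S_0),\Delta)\simeq\int^\oplus_{[-1/2,1/2]^d}(L^2(S),\Delta_\theta)\D\theta .
\]

\begin{lemma}\label{gap}
If $\theta\in[-\frac12,\frac12]^d$ stays outside a neighbourhood of $0$, the spectrum of $\Delta_\theta$ stays away from $0$. Moreover, there is $\varepsilon_0>0$ such that, for $|\theta|\le\varepsilon_0$, the spectral projector of $\Delta_\theta$ on $[0,\varepsilon_0]$ has rank at most one.
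\end{lemma}

\begin{proof}
Suppose that $\theta_i\to\theta$, $\|u_i\|=1$ and $\|\mathrm d_{\theta_i}u_i\|\to0$. The Laplacian of $S$ has a spectral gap and $|\mathrm d|u_i||\le|\mathrm d_{\theta_i}u_i|$, so $|u_i|\to|S|^{-1/2}$ in $L^2(S)$. By Rellich's theorem, a subsequence of $u_i$ converges in $L^2(S^c)$ to a non-zero solution of $\mathrm d_\theta u=0$. The periods of $\omega_\theta$ are then integers, so $\theta=0$ and $u$ is constant. This proves the first claim. If the second failed, we could choose such a sequence with $\int_{S^c}u_i=0$, which is impossible.
\end{proof}

\subsection{The zero mode in a cusp}

On functions of $y$ alone, the eigenvalue equation in a cusp with parameter $\alpha$ is
\[
 -y^2W''+4\pi^2\alpha^2y^2W=\kappa(1-\kappa)W.
\]
Let $F(a;X)=\sum_{i\ge0}X^i/((a)_i\,i!)$. For every $z\in\C$, one solution is
\begin{multline*}
 W(y;\kappa,\alpha,z)=y^\kappa F(\tfrac12+\kappa;\pi^2\alpha^2y^2)\\
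 -z\,\pi^{1-2\kappa}\frac{\varGamma(\frac12+\kappa)}{\varGamma(\frac32-\kappa)}\,y^{1-\kappa}F(\tfrac32-\kappa;\pi^2\alpha^2y^2).
\end{multline*}
The logarithmic derivative $\Lambda(\kappa,\alpha,z)=-W'(1)/W(1)$ is holomorphic near the origin and even in $\alpha$. It satisfies
\begin{equation}\label{Lam}
 \Lambda=-\kappa+2\pi z+O(|\kappa|^2+|\alpha|^2+|z|^2).
\end{equation}

Now let $\kappa$ and $\alpha$ be real, with $|\kappa|\le\frac14$, and take $z=|\alpha|^{1-2\kappa}$. Then $W=y^\kappa$ if $\alpha=0$. Otherwise, by the series expansion of the Bessel function,
\[
 W=\frac{2(\pi|\alpha|)^{1/2-\kappa}}{\varGamma(\frac12-\kappa)}\,y^{1/2}K_{1/2-\kappa}(2\pi|\alpha|y).
\]
Since $X^aK_a(X)$ is decreasing, $0<W\le y^\kappa$ in both cases. Green's formula, applied to two values of $\kappa$ with the same $\alpha$, gives
\begin{equation}\label{green}
 \int_1^\infty\frac{W(y)^2}{W(1)^2}\frac{\D y}{y^2}=-\frac{\mathrm d\Lambda}{\mathrm d\lambda}=-\frac{\partial_\kappa\Lambda-2\zeta\,\partial_z\Lambda}{1-2\kappa}.
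\end{equation}
Here $\zeta=z\log|\alpha|$, with $\zeta=0$ when $\alpha=0$.

\subsection{The lowest eigenvalue}

We treat the zero modes separately, in the spirit of the pseudo-Laplacians of Lax--Phillips and Colin de Verdi\`ere \cite{CdV}. Let $V\subset H^1(S)$ be the closed subspace of functions $u$ for which $\int_0^1u(x+iy)\D x$ is independent of $y\ge1$ in each cusp. Denote this constant by $[u]_j$, and put $u^\perp=u-[u]_j$ on $C_j$.

\begin{proposition}\label{eig}
There are functions $\cK(\theta,z)$, $u(\theta,\kappa,z)\in V$ and $\cN(\theta,\kappa,z,\zeta)$, holomorphic near the origin (with $z,\zeta\in\C^\nu$), and a neighbourhood $U$ of $0$ in $\R^d$, with the following properties.
\begin{enumerate}
\item[(a)] The function $\cK$ is real at real points, and
\begin{multline*}
 \cK=\frac{2\pi}{|S|}\sum_jz_j+Q(\theta'')\\
 +O\big(|z|^2+|z||\theta|+|\theta'||\theta|+|\theta''|^3\big).
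\end{multline*}
\item[(b)] For $\theta\in U$, the system
\[
 \kappa=\cK(\theta,z),\qquad z_j=|\alpha_j(\theta)|^{1-2\kappa}
\]
has a unique solution with $\kappa\in[-\frac14,\frac14]$. It satisfies $\kappa+|z|=O(|\theta|^{1/2})$ and $\kappa\ge c(|\theta'|+|\theta''|^2)$ for some $c>0$.
\item[(c)] For this solution, put $W_j=W(\cdot\,;\kappa,\alpha_j,z_j)$. Then
\[
 \varphi_\theta=u+\sum_j[u]_j\Big(\frac{W_j(y)}{W_j(1)}-1\Big)\mathbf 1_{C_j}
\]
is an $L^2$ eigenfunction of $\Delta_\theta$ with eigenvalue $\kappa(1-\kappa)$, and $\varphi_0=1$.
\item[(d)] With $\zeta_j=z_j\log|\alpha_j|$ we have $\|\varphi_\theta\|^2=\cN(\theta,\kappa,z,\zeta)$. Moreover, $\cN(0,0,0,\zeta)=|S|+4\pi\sum_j\zeta_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $\theta,\kappa,z$ as independent small complex parameters, and put $\lambda=\kappa(1-\kappa)$. With a dot denoting the complex bilinear product of one-forms, define on $V\times V$ the bilinear form
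\begin{align*}
 \cB(u,\tilde u)={}&\int_{S^c}(\mathrm d_\theta u\cdot\mathrm d_{-\theta}\tilde u-\lambda u\tilde u)\\
 &+\sum_j\int_{C_j}(\mathrm d_\theta u^\perp\cdot\mathrm d_{-\theta}\tilde u^\perp-\lambda u^\perp\tilde u^\perp)
 +\sum_j\Lambda(\kappa,\alpha_j,z_j)[u]_j[\tilde u]_j .
\end{align*}
Wirtinger's inequality gives $4\pi^2\iint|u^\perp|^2\D x\D y\le\iint|\partial_xu|^2\D x\D y$ in each cusp. So $\cB$ is a holomorphic family of bounded forms, even though $\omega_\theta$ may be unbounded.

At the origin $\cB$ is the Dirichlet form of $S$, which is invertible on $V_0=\{u\in V:\int_Su=0\}$. Near the origin there is therefore a unique $u=1+u_1$ with $u_1\in V_0$ and $\cB(u,V_0)=0$. It is holomorphic in the parameters, and $u_1$ vanishes at the origin. Set $E(\theta,\kappa,z)=\cB(u,1)$. For real parameters we have $\overline{u(\theta,\kappa,z)}=u(-\theta,\kappa,z)$, and $E=\cB(u,\overline u)$ is real.

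We now expand $E$. The term $\cB(u_1,1)$ vanishes to second order. Using \eqref{Lam} and $|S^c|+\nu=|S|$ to evaluate $\cB(1,1)$, we find
\[
 E=-|S|\kappa+2\pi\sum_jz_j+O(|\theta|^2+|\kappa|^2+|z|^2).
\]
If $\theta'=0$, $\kappa=0$, $z=0$ and $\theta''$ is real, then $\omega_\theta$ vanishes in the cusps and $E$ is the minimum of $\|\mathrm d_\theta u\|^2$ over $1+V_0$. Hence
\[
 E=\min_{\tilde u\in V_0}\|2\pi i\omega_\theta+\mathrm d\tilde u\|^2+O(|\theta''|^3)=|S|Q(\theta'')+O(|\theta''|^3).
\]
The minimum over $V_0$ is indeed the minimum over $H^1(S)$, because making the zero modes constant in the cusps does not increase the norm. By the implicit function theorem, $E=0$ is equivalent to $\kappa=\cK(\theta,z)$, with $\cK$ as in (a).

For small real $\theta$, the map $\kappa\mapsto\cK(\theta,(|\alpha_j|^{1-2\kappa})_j)$ is a contraction of $[-\frac14,\frac14]$ with values $O(|\theta|^{1/2})$. This proves (b), except for the lower bound.

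At the fixed point we have $\cB(u,V)=0$. Given $\chi\in\mathscr C_c^\infty(S)$, let $\tilde\chi\in V$ be obtained by replacing the zero mode of $\chi$ in each cusp with its value at $y=1$. Orthogonality of Fourier modes and an integration by parts against $W_j$ give
\[
 \int_S(\mathrm d_\theta\varphi_\theta\cdot\mathrm d_{-\theta}\chi-\lambda\varphi_\theta\chi)=\cB(u,\tilde\chi)=0 .
\]
Since $\varphi_\theta\in L^2$ and $S$ is complete, (c) follows. In particular $\lambda\ge0$, so $\kappa\ge0$ and $z_j\ge|\alpha_j|$. The error in (a) is $o(|z|+|\theta'|+|\theta''|^2)$, and the lower bound in (b) follows.

Finally,
\[
 \|\varphi_\theta\|^2=\int_{S^c}|u|^2+\sum_j\int_{C_j}|u^\perp|^2+\sum_j|[u]_j|^2\int_1^\infty\frac{W_j(y)^2}{W_j(1)^2}\frac{\D y}{y^2}.
\]
Replace $\overline u$ by $u(-\theta,\kappa,z)$ and use \eqref{green} and \eqref{Lam}. This gives (d).
\end{proof}

From now on $\kappa(\theta)$, $z(\theta)$ and $\zeta(\theta)$ denote the values in (b) and (d). We shrink $U$ so that $|\theta|\le\varepsilon_0$ and $\kappa(\theta)\le\varepsilon_0$ on $U$, and so that these values stay well inside a polydisc on which $\cN$ has no zero.

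\subsection{The amplitudes}

Let $\widetilde\varphi_\theta=e^{2\pi i\theta\cdot\Psi}\varphi_\theta$, a function on $S_0$. For $v\in\mathscr C_c^\infty(M_0)$ put
\[
 \ell^\pm_\theta(v)=\sum_n\frac{(\pm1)^n}{\Phi_n(\kappa(\theta))}\int_{S_0}P_nv\cdot\overline{\widetilde\varphi_\theta}.
\]

\begin{lemma}\label{amp}
The series converges absolutely and uniformly on $U$. For every $L\ge1$ there are polynomials $\Pi^\pm$, with $\Pi^\pm(0)=\vol(v)$, such that
\[
 \ell_\theta^\pm(v)=\Pi^\pm(\theta,\kappa(\theta),z(\theta))+O(|\theta|^L).
\]
\end{lemma}

\begin{proof}
Put $\delta=|\theta|+\kappa+|z|=O(|\theta|^{1/2})$. We claim that $\widetilde\varphi_\theta$ is a polynomial in $(\theta,\kappa,z)$ plus $\delta^{2L}$ times a remainder, where the coefficients and the remainder have norm $O(e^{CR})$ in $L^2(B(o,R))$ for some $C=C(L)$.

On $B(o,R)$, the height $y$ in the cusps and the function $\Psi$ are $O(e^R)$, and each point of $S$ has $O(e^{2R})$ preimages. Thus Taylor's formula gives an expansion of the required kind for $e^{2\pi i\theta\cdot\Psi}$, with bounds in the supremum norm. It does so too for the holomorphic functions $u$ and $[u]_j/W_j(1)$.

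It remains to expand $W_j(y)$. On the complex polydisc $|\kappa|\le\frac14$, $|\alpha|\le1/y$, $|z|\le1$ we have $W=O(y^2)$. By Cauchy's estimates, its Taylor coefficients of degree $i$ are $O(y^{i+2})$, and the remainder of order $2L$ is $O(y^2(\delta y)^{2L})$ as long as $\delta y$ is below a small constant. For larger $\delta y$, both the Taylor polynomial and the true value $0<W_j\le y$ obey this same bound. This proves the claim.

Now $P_nv$ is supported in a ball of radius $O(\log(2+|n|))$, and its norm decays faster than any power of $|n|$. The Taylor coefficients and remainders of $1/\Phi_n$ are $O(1+|n|)$. We may therefore sum the expansions over $n$. At $\theta=0$ only the term $n=0$ survives, and it equals $\vol(v)$.
\end{proof}

\section{Mixing asymptotics on Abelian covers}\label{S4}

\subsection{A Laplace integral}

For compact $S$ the next lemma is the usual Laplace method, as in \cite{PS,FR}. Here we treat $T^{-1/2}$ and $(\log T)/T$ as independent complex variables.

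\begin{lemma}\label{lap}
Let $\cA=\cA_1/\cN$, where $\cA_1(\theta,\kappa,z)$ is a polynomial multiplied by $\hc(\kappa)$. Then
\[
 \int_Ue^{-T\kappa(\theta)}\cA\big(\theta,\kappa(\theta),z(\theta),\zeta(\theta)\big)\D\theta
\]
has an expansion of the form in Theorem~\ref{A}, with $c_{0,0}=\sigma\cA_1(0)$ and $c_{1,1}=-2pD\,c_{0,0}$. If $p=0$, it has no logarithmic terms.
\end{lemma}

\begin{proof}
Put $\tau=T^{-1/2}$ and $\eta=(\log T)/T$. Substitute $\theta=(\tau^2\xi',\tau\xi'')$, with Jacobian $T^{-D}$, and write $\kappa=\tau^2s$. Set
\[
 X_j=|\alpha_j(\xi)|,\quad s_1=\|\xi'\|_*,\quad s_0=s_1+Q(\xi''),\quad R=1+|\xi'|+|\xi''|^2 .
\]
By Proposition~\ref{eig}(b), the region $R>T^{1/10}$ contributes less than any power of $1/T$.

In the new variables,
\[
 z_j=\tau^2Z_j,\qquad \zeta_j=Z_j(\tau^2\log X_j-\eta),\qquad Z_j=X_je^{2s(\eta-\tau^2\log X_j)},
\]
with $Z_j=\zeta_j=0$ if $X_j=0$. The equation for $\kappa$ becomes
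\begin{equation}\label{fix}
 s=\tau^{-2}\cK(\tau^2\xi',\tau\xi'',\tau^2Z).
\end{equation}

Fix $\xi$ and a small constant $\epsilon>0$. Let $\tau,\eta,s$ be complex, with
\[
 |\tau|,|\eta|\le\epsilon R^{-3},\qquad |s-s_0|\le2 .
\]
Then $s=O(R)$ and $X_j=O(R)$. Using $|e^a-1|\le|a|e^{|a|}$, we obtain
\[
 |Z_j-X_j|+|\zeta_j|\le C\epsilon R^{-2}X_j(1+|\log X_j|)\max(X_j,X_j^{-1})^{1/4}\le C'\epsilon .
\]
By Proposition~\ref{eig}(a), the right side of \eqref{fix} is holomorphic, also at $\tau=0$. It equals
\[
 \frac{2\pi}{|S|}\sum_jZ_j+Q(\xi'')+O(|\tau|R^2)=s_0+O(\epsilon).
\]
For $\epsilon$ small, independently of $\xi$, Rouch\'e's theorem gives a unique solution $s(\tau,\eta;\xi)$ with $|s-s_0|<1$, holomorphic in $(\tau,\eta)$. If $R\le T^{1/10}$ and $T$ is large, the actual values of $\tau$ and $\eta$ lie in the polydisc of half the radius. For these values the solution is real by uniqueness, so it equals $T\kappa(\theta)$.

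The integrand $e^{-s}\cA$ is thus a holomorphic function $Y(\tau,\eta;\xi)$ on the polydisc, bounded by $Ce^{-s_0}$. Since $\eta\le\tau$ for the actual values, Cauchy's estimates give, for every $L$,
\[
 Y=\sum_{i+l<L}Y_{i,l}(\xi)\tau^i\eta^l+O(\tau^LR^{3L}e^{-s_0}),\qquad Y_{i,l}=O(R^{3(i+l)}e^{-s_0}).
\]
We integrate this and extend the integrals of the coefficients to $\R^d$, at a negligible cost. The function $Y$ is invariant under $(\tau,\xi'')\mapsto(-\tau,-\xi'')$, so the terms with $i$ odd integrate to zero. This proves the expansion, with
\[
 c_{j,l}=\int_{\R^d}Y_{2(j-l),l}(\xi)\D\xi .
\]
If $p=0$, all $X_j$ vanish and $Y$ does not depend on $\eta$.

To compute the first coefficients, set $\tau=0$. Equation \eqref{fix} then reads $s=s_1e^{2\eta s}+Q(\xi'')$, so that $s=s_0+2\eta s_0s_1+O(\eta^2)$. Proposition~\ref{eig}(d) gives $\cN=|S|(1-2\eta s_1e^{2\eta s})$. Therefore
\[
 Y_{0,0}=\frac{\cA_1(0)}{|S|}e^{-s_0},\qquad Y_{0,1}=-2s_1(s_0-1)\,Y_{0,0}.
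\]
Under the probability density proportional to $e^{-s_0}$, the variables $s_1$ and $Q$ are independent. By homogeneity, the means of $s_1$, $s_1^2$ and $Q$ are $p$, $p(p+1)$ and $q/2$. The mean of $s_1(s_0-1)$ is thus $p(p+1)+pq/2-p=pD$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}

By Lemma~\ref{gap}, we can choose $\varepsilon\le\min(\varepsilon_0,\frac3{16})$ so small that $\Delta_\theta$ has no spectrum in $[0,\varepsilon]$ for $\theta\notin U$. For $\theta\in U$, the only spectrum it can have there is the simple eigenvalue of $\varphi_\theta$. Proposition~\ref{red} and the Floquet decomposition give
\[
 \langle v\circ g_T,w\rangle=\int_Ue^{-T\kappa(\theta)}\,\hc(\kappa(\theta))\frac{\ell_\theta^+(v)\overline{\ell_\theta^-(w)}}{\|\varphi_\theta\|^2}\D\theta+O(e^{-\varepsilon T}).
\]
The characters in $U$ whose eigenvalue exceeds $\varepsilon$ have been included in the integral, since they contribute $O(e^{-\varepsilon T})$.

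By Lemma~\ref{amp}, the factor multiplying the exponential equals $\cA+O(|\theta|^L)$, where $\cA$ is as in Lemma~\ref{lap} and $\cA_1(0)=\vol(v)\vol(\overline w)$. As $\kappa(\theta)\ge c|\theta|^2$, the error contributes $O(T^{-L/2})$. Since $L$ is arbitrary and asymptotic expansions are unique, Lemma~\ref{lap} proves the theorem for the geodesic flow.

For the horocycle flow, write $n_t=k_1(t)a_rk_2(t)$. Here $2\cosh r=2+t^2$, so $r=T+O(t^{-2})$. The matrix $n_t/t$ converges at rate $1/t$ to a matrix of rank one, so we can take $k_i(t)=k_i+O(1/t)$ for fixed $k_i\in K$. As $v$ and $w$ are smooth,
\[
 \langle v\circ h_t,w\rangle=\langle\pi(a_T)\pi(k_2)v,\pi(k_1^{-1})w\rangle+O(e^{-T/2}).
\]
Rotations preserve $\mathscr C_c^\infty(M_0)$ and the integrals, so the result follows from the geodesic case. \qed

\section{Proof of Theorems~\ref{B} and~\ref{C}}\label{S5}

\subsection{Limits of normalised correlations}

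Let $S_0$ be a complete hyperbolic surface with $\lambda_0=0$, and take $\varepsilon=\frac3{16}$. We study limit kernels, as is customary for ratio limits of heat kernels \cite{Pin}. Since $t^{-1}\log p_t(o,o)\to-\lambda_0$ \cite{CK}, the support of $\mu_o$ contains $0$. Hence $\rho(r)=e^{-o(r)}$. For $f,f'\in\mathscr C_c^\infty(S_0)$ put
\[
 A_r(f,f')=\frac{\langle\pi(a_r)f,f'\rangle}{\rho(r)},\qquad
 B_r(f,f')=\frac1{\rho(r)}\int_{[0,\varepsilon]}e^{-\kappa r}\D\mu_{f,f'}.
\]
The form $A_r$ is given by a positive measure on $S_0\times S_0$, while $B_r$ is positive semidefinite.

For a radial function $k\in\mathscr C_c^\infty(\mathbb H)$, let $k_x$ be its periodisation on $S_0$ centred at $x$. Then $\mu_{k_o,k_o}=|\widehat k|^2\mu_o$, where the spherical transform $\widehat k$ is continuous and $\widehat k(0)=\int k$. Also $\Delta_xk_x=\Delta k_x$. We fix one such $k\ge0$ with $\int k=1$.

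\begin{lemma}\label{conc}
For $f$ supported in a fixed compact set, $A_r(f,f)$ and $B_r(f,f)$ are $O(\|f\|_\infty^2)$, uniformly in $r\geq0$. For every continuous function $b$, as $r\to\infty$,
\[
 \frac1{\rho(r)}\int_{[0,\varepsilon]}b(\lambda)e^{-\kappa r}\D\mu_{f,f'}=b(0)B_r(f,f')+o(1).
\]
\end{lemma}

\begin{proof}
Choose a radial $\tilde k\ge0$ with $\tilde k_o\ge1$ on the compact set. By positivity, $|A_r(f,f)|\le\|f\|_\infty^2A_r(\tilde k_o,\tilde k_o)$, and the last factor is bounded by \eqref{sph}. Since $\hc\ge1$, the bound for $B_r$ also follows from \eqref{sph}.

For the second claim, use $2|\mu_{f,f'}|\le\mu_{f,f}+\mu_{f',f'}$. The integral of $b-b(0)$ over $[0,\delta]$ contributes $O(\sup_{[0,\delta]}|b-b(0)|)$. The rest contributes $O(e^{-\delta r}/\rho(r))=o(1)$.
\end{proof}

It follows that $A_r-B_r\to0$, that $B_r(k_o,k_o)\to1$, and that $B_r(\Delta f,f')$ and $B_r(f,\Delta f')$ tend to $0$. The measures $A_r$ are locally bounded, so they have vague limit points as $r\to\infty$. Any limit point is harmonic in each variable. By elliptic regularity it has a smooth density $H(x,x')\ge0$, which is a positive semidefinite kernel. By the mean value property,
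\begin{equation}\label{diag}
 H(x,x)=\lim B_r(k_x,k_x)
\end{equation}
along the chosen sequence. In particular, $H(o,o)=1$.

\begin{lemma}\label{crit}
If every limit point $H$ is constant, then \eqref{mix} holds.
\end{lemma}

\begin{proof}
In this case $B_r(f,f')\to\int f\int\overline{f'}$. Let $v,w\in\mathscr C_c^\infty(M_0)$ be $K$-finite. The sum in Proposition~\ref{red} is then finite, and Lemma~\ref{conc} shows that
\[
 \frac{\langle\pi(a_r)v,w\rangle}{\rho(r)}\longrightarrow\sum_{n,m}\frac{(-1)^m}{\Phi_n(0)\Phi_m(0)}\int P_nv\int\overline{P_mw}=\vol(v)\vol(\overline w).
\]
The $K$-translates of $v$ and $w$ span finite-dimensional spaces, so the convergence is uniform over these translates. This gives \eqref{mix} for $v$ and $w$.

Any continuous compactly supported function is a uniform limit of smooth $K$-finite functions supported in a fixed compact set. Choose $f\ge0$ in $\mathscr C_c^\infty(S_0)$ with $f\ge1$ on the projection of that set. For $v,w$ supported there,
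\[
 |\langle\pi(g)v,w\rangle|\le\|v\|_\infty\|w\|_\infty\,\rho(r(g))\,A_{r(g)}(f,f).
\]
The last factor is bounded, so \eqref{mix} passes to the limit.
\end{proof}

Since $|\rho'|\le\rho/2$, we have $\rho(r(n_t))\sim\rho(2\log t)$. Thus \eqref{mix} gives Krickeberg mixing for both flows, at the stated rates.

\begin{proof}[Proof of Theorem~\ref{C}]
The kernel $H$ is non-negative and harmonic in each variable, so it is constant, and Lemma~\ref{crit} applies. By the Hopf--Tsuji--Sullivan theorem \cite{Sul}, the geodesic flow is ergodic exactly when Brownian motion on $S_0$ is recurrent. Recurrence implies both hypotheses of the theorem.
\end{proof}

\subsection{Amenability implies mixing}

We use the following theorem of Brooks \cite{Bro}, extended to non-compact bases in \cite{BMP1,BMP2}: \emph{a regular cover of a finite-area hyperbolic surface has $\lambda_0=0$ if and only if its deck group is amenable.} The hypothesis in \cite{BMP2} is that the bottom of the spectrum of the base lies below its essential spectrum. Here these are $0$ and $[\frac14,\infty)$.

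\begin{proposition}\label{const}
If $S_0$ is a regular cover of $S$ with $\lambda_0=0$, then every limit point $H$ is constant.
\end{proposition}

\begin{proof}
The function $h(x)=H(x,x)$ is invariant under $\Gal$, so it descends to $S$. Since $H$ is harmonic in each variable and positive semidefinite, in an orthonormal frame we have
\begin{equation}\label{sub}
 -\Delta h(x)=2\sum_i(\partial_{x_i}\partial_{x_i'}H)(x,x)\ge0 .
\end{equation}
Thus $h$ is subharmonic. We must control its growth in the cusps.

Consider the smooth $L^2(S_0)$-valued function
\[
 F_r(x)=\rho(r)^{-1/2}\,\mathbf 1_{[0,\varepsilon]}(\Delta)\,e^{-\kappa(\Delta)r/2}k_x .
\]
Its norm $N_r(x)=B_r(k_x,k_x)^{1/2}$ descends to $S$. We have $\|\Delta_xF_r\|=\|\Delta F_r\|\le\frac3{16}N_r$. Together with $|\mathrm dN_r|\le\|\mathrm dF_r\|$, this gives
\[
 \Delta N_r\le\tfrac3{16}N_r\qquad\text{wherever }N_r>0 .
\]
At height $y$ in a cusp, only $O(y)$ elements of $\Gamma$ move a point by a given bounded amount. Hence $\|k_x\|^2=O(y)$, and $N_r=O_r(y^{1/2})$.

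For $\delta>0$, the function $\beta=y^{1/3}+\delta y^{2/3}$ satisfies $\Delta\beta=\frac29\beta$, and $N_r/\beta\to0$ as $y\to\infty$. At a positive interior maximum of $N_r/\beta$ we would have $\Delta N_r\ge\frac29N_r$. This is impossible, because $\frac29>\frac3{16}$. Letting $\delta\to0$, we conclude that
\[
 N_r\le y^{1/3}\max_{\{y=1\}}N_r
\]
in each cusp. By Lemma~\ref{conc}, the maximum is bounded uniformly in $r$. So $h=O(y^{2/3})$ by \eqref{diag}.

Applying the maximum principle to $h-\delta y$ and letting $\delta\to0$, we see that $h$ attains its maximum in $S^c$. It is therefore constant. Each term in \eqref{sub} is non-negative, so each vanishes. The Cauchy--Schwarz inequality for the kernel $H$ then gives $\partial_{x_i}H(x,x')=0$ for all $x,x'$. By symmetry, $H$ is constant.
\end{proof}

With Lemma~\ref{crit}, this shows that (1) implies \eqref{mix}, and hence (2) and (3).

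Suppose also that $\log p_r(o,o)=o(\sqrt r)$. Choose $\delta_r\to0$ so that $e^{-\delta_r\sqrt r}=o(p_r(o,o))$. Since $\kappa\ge\lambda$, the range $\lambda>\delta_r/\sqrt r$ contributes $O(e^{-\delta_r\sqrt r})$ to both $\rho(r)$ and $p_r(o,o)$. In the remaining range, $r\kappa=r\lambda+O(\delta_r^2)$. Thus $\rho(r)\sim p_r(o,o)$.

\subsection{Mixing implies amenability}

Assume (2) or (3). The group $\Gamma_0$ is not trivial, since otherwise correlations would vanish for large times. Being normal in a lattice, it is non-elementary, so its critical exponent is positive.

Let $f=k_o$ and $C(r)=\langle\pi(a_r)f,f\rangle$. Correlations of $K$-invariant functions depend only on $r(g)$, and we have $\int f=1$ and $\int\Delta f=0$. Hence, for either flow, mixing implies that $C(r)>0$ for large $r$ and that
\[
 C''+\coth r\;C'=-\langle\pi(a_r)\Delta f,f\rangle=o(C).
\]
The first equality is Darboux's equation for spherical means. The function $u=C'/C$ is defined on a half-line and satisfies
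\[
 u'=-u(u+1)+o(1+|u|).
\]
Fix a small $\delta>0$. For some $c>0$ and all large $r$, we have $u'\le-cu^2$ when $u\ge\delta$ or $u\le-1-\delta$, and $u'\ge c$ when $-1+\delta\le u\le-\delta$. Since $u$ does not blow up, it tends to $0$ or to $-1$.

If $u\to-1$, then $\int_0^\infty C(r)e^{-sr}\sinh r\D r$ is finite for every $s>0$. By unfolding, this integral is comparable to the Poincar\'e series of $\Gamma_0$ at $s$. This contradicts the positivity of the critical exponent.

So $u\to0$, and $C(r)=e^{o(r)}$. If $\lambda_0$ were positive, then \eqref{sph} with $\varepsilon<\lambda_0$ would make $C$ decay exponentially. Hence $\lambda_0=0$ and $\Gal$ is amenable. This completes the proof of Theorem~\ref{B}. \qed

\end{document}
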